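\documentclass[a4paper]{article}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}{\mathbf{n}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{On the exact noise threshold for the sharp interface limit\\ of the stochastic Allen-Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Allen-Cahn equation forced by a white noise in time, mollified with a kernel $\rho$ at scale $\tau$. We give a necessary and sufficient condition on $\tau$ for convergence to motion by mean curvature with Brownian forcing. The threshold lies at $\tau\sim 27\|\rho\|_{L^2}^2\,\epsilon^2|\log\epsilon|$. For $\tau=\epsilon^\gamma$ this enlarges the range $\gamma<\frac23$ of Weber \cite{We10} and of Lions and Souganidis \cite{LS20} to $\gamma<2$, and shows that the interface is destroyed for $\gamma\ge2$. The convergence holds beyond singularities, and the limit flow almost surely does not fatten.
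\end{abstract}

\section{Introduction and main result}

{\em 1. Setting and main result:} Let $D\subset\R^n$, $n\ge2$, be a smooth bounded domain and let $f(u)=u-u^3$. We study
\begin{align}\label{SAC}
\nonumber \partial_t u^\epsilon&=\Delta u^\epsilon+\epsilon^{-2}f(u^\epsilon)+\epsilon^{-1}\xi^\epsilon(t) &&\text{in } D\times(0,\infty),\\
\partial_\nu u^\epsilon&=0 &&\text{on }\partial D\times(0,\infty),\\
\nonumber u^\epsilon(\cdot,0)&=u_0^\epsilon &&\text{in } D.
\end{align}
The noise $\xi^\epsilon$ is the derivative of a Brownian motion $W$ mollified with a kernel $\rho$ at a scale $\tau=\tau_\epsilon\ge0$, where $\tau_\epsilon\to0$. The value $\tau=0$ stands for white noise. Set $\sigma^2=\int\rho^2$ and
\begin{equation}\label{Lambda}
\Lambda_\epsilon=\frac1{\tau_\epsilon}\exp\Bigl(-\frac{2\,\tau_\epsilon}{27\,\sigma^2\epsilon^2}\Bigr)\in(0,\infty].
\end{equation}

Let $U_0$ be a nonempty open set with $\overline{U_0}\subset D$, and let $d_0$ be the signed distance to $\Sigma_0=\partial U_0$, negative in $U_0$. The initial data are deterministic and continuous on $\overline D$. We assume that $|u_0^\epsilon|\le N$ for some $N\ge2$, and that
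\begin{equation}\label{data}
\limsup_{\epsilon\to0}\sup_{\{d_0\le-a\}}u_0^\epsilon<0<\liminf_{\epsilon\to0}\inf_{\{d_0\ge a\}}u_0^\epsilon\qquad\text{for every }a>0.
\end{equation}
We call them {\em well prepared} if moreover $|u^\epsilon_0|\le1+o(1)$ and $u_0^\epsilon\to\operatorname{sign}d_0$ locally uniformly on $\overline D\setminus\Sigma_0$.

The limit interface has inward normal velocity
\[
V=(n-1)\kappa+c_0\dot W,\qquad c_0=3/\sqrt2,
\]
where $\kappa$ is the mean curvature. It is defined for all times by the level set function $v$ of Section \ref{secMCF}. We write $\Sigma_t=\{v(\cdot,t)=0\}$ and $\chi_t=\operatorname{sign}v(\cdot,t)$. If $D$ is convex, the interface meets $\partial D$ at a right angle and we set $T^*=\infty$. Otherwise $T^*>0$ is the first time at which it reaches $\partial D$.

\begin{thm}\label{MR}
Let $U_0$ have Lipschitz boundary, or more generally satisfy \eqref{cork} below. Then the following hold.
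\begin{itemize}
\item[(i)] For every $t>0$ the set $\Sigma_t$ has Lebesgue measure zero almost surely.
\item[(ii)] The convergence
\begin{equation}\label{conv}
\mathbf 1_{\{t<T^*\}}\,\|u^\epsilon(\cdot,t)-\chi_t\|_{L^2(D)}\to0
\end{equation}
holds in probability for every $t>0$ if and only if $\Lambda_\epsilon\to0$. For every $t>0$ it holds almost surely if $\liminf\tau_\epsilon/(\epsilon^2|\log\epsilon|)>27\sigma^2$.
\item[(iii)] Suppose that $\tau_\epsilon/(\epsilon^2|\log\epsilon|)\to\infty$. Then almost surely $u^\epsilon\to\operatorname{sign}v$ locally uniformly in $\{v\ne0\}\cap(\overline D\times(0,T^*))$, and \eqref{conv} is uniform on every compact subinterval of $(0,T^*)$ on which all $\Sigma_t$ have measure zero. For well prepared data, $(0,T^*)$ can be replaced by $[0,T^*)$.
\item[(iv)] There is $c_1>0$, depending only on $\rho$, such that for all $t,\eta>0$
\[
\PP\bigl[\osc_D u^\epsilon(\cdot,t)>\eta\bigr]\le e^{-c_1t\Lambda_\epsilon}+o(1)\qquad\text{as }\epsilon\to0.
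\]
\end{itemize}
\end{thm}

For $\tau=\epsilon^\gamma$, part (iii) applies whenever $0<\gamma<2$. By Remark \ref{smooth} it contains the short time convergence which \cite{We10} proves for $\gamma<\frac23$. For $\gamma\ge2$ and for white noise one has $\Lambda_\epsilon\to\infty$, so the solution becomes constant in space. For $\tau=A\epsilon^2|\log\epsilon|$ the limit holds in probability exactly when $A\ge27\sigma^2$.

The condition has a simple meaning. The nonlinearity $f+\delta$ is bistable precisely for $|\delta|<\delta_*=2/(3\sqrt3)$, and up to a constant $\Lambda_\epsilon$ is the rate at which $|\epsilon\xi^\epsilon|$ crosses $\delta_*$. So the only obstruction to the sharp interface limit is the temporary disappearance of one of the wells.

Two points are left open. For nonconvex $D$ we do not go beyond $T^*$, because the available theory for the limit equation with boundary contact \cite{GS24} requires convexity. Also, the exceptional event in (i) depends on $t$, so after a singularity we do not know that \eqref{conv} is uniform in time.

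\vskip2ex
{\em 2. The white noise approximation:} We use the noise of \cite{We10}. Let $W$ be a two-sided Brownian motion with $W(0)=0$. Let $\rho\ge0$ be smooth, even and supported in $[-1,1]$, with $\int\rho=1$. Put $\rho_\tau=\tau^{-1}\rho(\cdot/\tau)$ and
\begin{equation}\label{xi}
\xi_\tau(t)=(W*\rho_\tau)'(t)=\int\rho_\tau'(r)\bigl(W(t-r)-W(t)\bigr)\,dr,\qquad \xi^\epsilon=\xi_{\tau_\epsilon}.
\end{equation}
For $\tau=0$, \eqref{SAC} is solved pathwise as an equation for $u^\epsilon-\epsilon^{-1}W$.

\begin{prop}\label{noise}
Fix $T>0$ and $t\ge0$.
\begin{itemize}
\item[(i)] For $z>0$ one has $\PP[\sup_{[0,T]}|\xi_\tau|>z\sigma\tau^{-1/2}]\le C(1+T/\tau)e^{-z^2/2}$. In particular
\[
\PP\Bigl[\sup_{[0,T]}|\epsilon\xi^\epsilon|>\delta_*\Bigr]\le C(\tau_\epsilon+T)\Lambda_\epsilon .
\]
\item[(ii)] Almost surely $\sup_{[0,T]}|\xi_\tau|\le(\sigma+o(1))\sqrt{2|\log\tau|/\tau}$ as $\tau\to0$.
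\item[(iii)] Almost surely $\xi_\tau(t)=O\bigl(\sqrt{\log|\log\tau|/\tau}\bigr)$ as $\tau\to0$.
\end{itemize}
\end{prop}
\begin{proof}
The process $\sigma^{-1}\tau^{1/2}\xi_\tau(\tau\,\cdot)$ is smooth, stationary and standard Gaussian, and its law does not depend on $\tau$. By Rice's formula \cite{AW09} it crosses the levels $\pm z$ on average $Ce^{-z^2/2}$ times per unit time. This gives (i).

For (ii) let $\alpha\in(0,1)$ and $\tau_j=(1+\alpha)^{-j}$. By (i) and the Borel-Cantelli lemma, the bound holds along $\tau_j$ with the constant $(1+\alpha)\sigma$. For $\tau_{j+1}\le\tau\le\tau_j$ we have $\|\rho_\tau'-\rho'_{\tau_j}\|_{L^1}\le C\alpha/\tau$. So \eqref{xi} and L\'evy's modulus of continuity give $|\xi_\tau-\xi_{\tau_j}|\le C\alpha\sqrt{|\log\tau|/\tau}$ on $[0,T]$ for large $j$. Now let $\alpha\to0$. Part (iii) follows from \eqref{xi} and the law of the iterated logarithm.
\end{proof}

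We mostly work in the fast time $s=t/\epsilon^2$, with the notation
\[
S=T/\epsilon^2,\qquad L=\tau/\epsilon^2,\qquad B(s)=\epsilon^{-1}W(\epsilon^2s),\qquad h(s)=\epsilon\xi_\tau(\epsilon^2s)=(B*\rho_L)'(s).
\]
Then $B$ is a Brownian motion, and $u(x,s)=u^\epsilon(\epsilon x,\epsilon^2s)$ solves $u_s=\Delta u+f(u)+h$. The solutions which are constant in space solve
\begin{equation}\label{ODE}
\dot y=f(y)+h(s).
\end{equation}
Put $a_*=1/\sqrt3$, so that $f(\pm a_*)=\pm\delta_*$. As long as $|h|\le\delta_*$, the intervals $[-N,-a_*]$, $[a_*,N]$ and $[-N,N]$ are invariant under \eqref{ODE}, and $|u|\le N$. We often use that $f'\le1$.

\vskip2ex
{\em 3. Motivation and related works:} Without noise, Evans, Soner and Souganidis \cite{ESS92} proved convergence to the level set flow for all times. Forcing terms were included in \cite{BSS93}, and convex domains in \cite{KKR95}. The stochastic problem was introduced by Funaki \cite{Fu99}, who treated convex curves in the plane. Weber \cite{We10} obtained almost sure convergence in every dimension, for short times, well prepared data and $\gamma<\frac23$. Alfaro, Antonopoulou, Karali and Matano \cite{AAKM} allowed general data in the same range. Lions and Souganidis \cite{LS20} proved convergence away from the zero level set for all times, in $\R^n$ and for general balanced nonlinearities. Their assumption $\epsilon\dot\xi^\epsilon\to0$ again means $\gamma<\frac23$. Recently Xu and Zhou \cite{XZ26} treated space dependent noise and nonlinear diffusion for short times, under a stronger restriction on $\dot\xi^\epsilon$.

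In these works the barriers are built from the travelling wave for the current value of the noise. The time derivative of this wave is an error term, and this is what restricts $\dot\xi^\epsilon$. We use an exact solution of the forced one-dimensional equation instead; see \cite{Sh06} for fronts in time dependent bistable equations. Its position is a nonlinear functional of the whole past of the noise. Near the threshold an expansion of this functional would gain only a power of $|\log\epsilon|$ at each order, whereas a factor $\epsilon$ is needed. We show that its nonlinear part is odd and has a small Lipschitz constant in the Cameron-Martin directions, and conclude by Gaussian concentration. The correction terms in our barriers are those of Fife and McLeod \cite{FM77}. The use of a truncated distance to a level set comes from \cite{ESS92,BSS93}.

That Brownian forcing can remove fattening was shown for particular planar curves by Dirr, Luckhaus and Novaga \cite{DLN01} and by Souganidis and Yip \cite{SY04}. Part (i) proves it in every dimension and for all Lipschitz initial sets. Part (iv) is an instance of synchronization by noise. For \eqref{ODE} with white noise this is due to Crauel and Flandoli \cite{CF98}, and the role of order preservation is explained in \cite{CS04}. Here we need a version which is uniform in the correlation time.

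\vskip2ex
{\em 4. Structure of the paper:} Section \ref{secMCF} introduces the limit flow and shows that it does not fatten. Section \ref{secTW} treats the one-dimensional front, and Section \ref{secCSS} builds barriers from it. Section \ref{secLoss} shows how the interface is lost and ends with the proof of Theorem \ref{MR}.

\section{Stochastic motion by mean curvature}\label{secMCF}

Let $G=D$ if $D$ is convex. Otherwise let $G$ be an open ball containing $\overline D$. For a path $Z$ with $Z(0)=0$ consider
\begin{equation}\label{LS}
\partial_tv=F(\nabla v,D^2v)+|\nabla v|\,\dot Z\quad\text{in }G,\qquad \partial_\nu v=0\quad\text{on }\partial G,
\end{equation}
where $F(p,A)=\tr A-|p|^{-2}Ap\cdot p$. We use the following known results.

\begin{thm}\label{known}
\begin{itemize}
\item[(i)] {\em(\cite{GS93,Gi06})} Let $Z\in C^1([0,T])$. For continuous initial data, \eqref{LS} has a unique continuous viscosity solution, and the comparison principle holds. If $v$ is a solution and $\vartheta$ is continuous and nondecreasing, then $\vartheta(v)$ is a solution.
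\item[(ii)] {\em(\cite{GS24}, Section 6, extending \cite{LS98})} Let $v^Z$ be the solution with initial datum $d_0$. The map $Z\mapsto v^Z$ extends to continuous paths, and it is continuous for the uniform norms on $[0,T]$ and on $\overline G\times[0,T]$.
\end{itemize}
\end{thm}

We set $v=v^{c_0W}$. If $G\neq D$, then $T^*$ is the first time at which $\{v(\cdot,t)\le0\}$ meets $\overline G\setminus D$. Note that \eqref{LS} is invariant under $(v,Z)\mapsto(-v,-Z)$.

\begin{lemma}\label{balls}
Let $Z$ and $Z'$ be continuous paths starting at $0$.
\begin{itemize}
\item[(i)] Fix a sign, $x_0\in\overline G$ and $r>0$. Assume that $R(t)=R_0\pm Z(t)-(n-1)t/r>r$ on $[0,t_1]$, and that $\pm d_0\ge a$ on $\{|x-x_0|\le R_0\}$. Then $\pm v^Z(x,t)\ge a$ for $t\le t_1$ and $|x-x_0|\le R(t)$.
\item[(ii)] Assume that $Z-Z'$ is constant on $[t_0,\infty)$. If $\{v^Z(\cdot,t)\le0\}\subset\{v^{Z'}(\cdot,t)<0\}$ for $t=t_0$, then the same holds for all $t\ge t_0$.
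\end{itemize}
\end{lemma}
\begin{proof}
(i) By symmetry and Theorem \ref{known} (ii), it suffices to treat the lower sign and smooth $Z$. Let $\alpha>0$, and let $\vartheta$ be smooth and nondecreasing with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta(z)\ge z-\alpha$. The function $-a+\alpha+\vartheta(|x-x_0|-R(t))$ lies above $d_0$ at $t=0$. It is a supersolution, since $(n-1)/|x-x_0|\le(n-1)/r$ wherever $\vartheta'\ne0$, and since its normal derivative is nonnegative by the convexity of $G$. Compare and let $\alpha\to0$.

(ii) By compactness there is a continuous nondecreasing $\vartheta$ with $\vartheta(0)<0$ and $v^{Z'}\le\vartheta(v^Z)$ at time $t_0$. For smooth paths, $\max_{\overline G}(v^{Z'}-\vartheta(v^Z))$ is nonincreasing on $[t_0,\infty)$ by Theorem \ref{known} (i). This passes to continuous paths by approximation.
\end{proof}

Taking $R_0=(n+2)r$ in (i) gives
\begin{equation}\label{short}
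|v-d_0|\le(n+2)r\quad\text{on }\overline G\times[0,t]\qquad\text{if }t\le r^2\text{ and }\sup_{[0,t]}|c_0W|\le r.
\end{equation}
In particular $T^*>0$. To exclude fattening we only need the condition
\begin{equation}\label{cork}
\liminf_{\varrho\to0}\ \frac1\varrho\,\sup_{x\in U_0}\dist\bigl(x,\{d_0\le-\varrho\}\bigr)<\infty .
\end{equation}
It holds for Lipschitz domains and for finite unions of them, such as touching balls.

\begin{prop}\label{nofat}
Assume \eqref{cork}. Then $\PP[v(x,t)=0]=0$ for all $x\in\overline G$ and $t>0$.
\end{prop}
\begin{proof}
Choose $A$ and $\varrho_j\downarrow0$ such that every point of $\overline{U_0}$ lies within distance $A\varrho_j$ of $\{d_0\le-\varrho_j\}$. Fix $k>0$, write $Z=c_0W$, and set
\[
r_j=\frac{\varrho_j}{k+n+2},\qquad g_j(t)=(A+1)\varrho_j\min\{t/r_j^2,1\},\qquad E_j=\Bigl\{\sup_{[0,r_j^2]}|Z|\le kr_j\Bigr\}.
\]
The probability $p_k$ of $E_j^c$ does not depend on $j$, and $p_k\to0$ as $k\to\infty$.

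On $E_j$ we apply Lemma \ref{balls} (i) with $r=a=r_j$ and $R_0=(k+n+1)r_j$. If $d_0(x_0)\ge\varrho_j$, it gives $v^Z(x_0,r_j^2)>0$. If $d_0(x_0)\le-\varrho_j$, it gives $v^{Z-g_j}(\cdot,r_j^2)<0$ within distance $(A+1)\varrho_j$ of $x_0$. These balls cover $\{d_0<\varrho_j\}$. Hence
\[
\{v^Z(\cdot,r_j^2)\le0\}\subset\{d_0<\varrho_j\}\subset\{v^{Z-g_j}(\cdot,r_j^2)<0\}\qquad\text{on }E_j .
\]
By Lemma \ref{balls} (ii) and the Cameron-Martin theorem, as soon as $r_j^2\le t$,
\[
\PP[v(x,t)\le0]\le p_k+\PP[v^{Z-g_j}(x,t)<0]=p_k+\EE\bigl[M_j\mathbf 1_{\{v(x,t)<0\}}\bigr].
\]
The density $M_j$ has mean one and is measurable with respect to $\mathcal F_j=\sigma(W(t'):0\le t'\le r_j^2)$. It is bounded in $L^2$ uniformly in $j$, because $\|\dot g_j\|_{L^2}=(A+1)(k+n+2)$. By backward martingale convergence and Blumenthal's zero-one law, $\PP[v(x,t)<0\mid\mathcal F_j]\to\PP[v(x,t)<0]$ in $L^2$. So the last expectation tends to $\PP[v(x,t)<0]$. Thus $\PP[v(x,t)=0]\le p_k$ for every $k$.
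\end{proof}

\begin{rem}\label{smooth}
If $\Sigma_0$ is of class $C^{2,\alpha}$, then for short times $\Sigma_t$ is the classical flow of \cite{DLN01} used in \cite{We10}. To see this, let $d$ be the signed distance to the classical flow driven by a smooth $Z$. Then $|\partial_td-\Delta d-\dot Z|\le C|d|$ near the surface. So for small $\eta$ the functions $\min\{e^{-Ct}d_+,\eta\}$ and $-\min\{e^{-Ct}d_-,\eta\}$ are a sub- and a supersolution of \eqref{LS}, and comparison gives $v^Z_\pm\ge\min\{e^{-Ct}d_\pm,\eta\}$. The constants are uniform under $C^2$ convergence of the surfaces. The stability result of \cite[Section 4]{DLN01} and Theorem \ref{known} (ii) therefore give the same inequalities for $Z=c_0W$.
\end{rem}

\section{Travelling waves with slowly varying forcing}\label{secTW}

Fix $\delta_0=0.35$ and $\delta_1=0.37$, so that $\frac13<\delta_0<\delta_1<\delta_*$. For $|\delta|\le\delta_1$ the zeros of $f+\delta$ satisfy $m_-(\delta)<-a_*<m_0(\delta)<a_*<m_+(\delta)$. Define $m(z,\delta)$ and $c(\delta)$ by
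\[
m'=\tfrac1{\sqrt2}(m-m_-)(m_+-m),\qquad m(0,\delta)=0,\qquad c(\delta)=-\tfrac3{\sqrt2}\,m_0(\delta).
\]
Since $m_-+m_0+m_+=0$, one finds
\begin{equation}\label{TW}
m''-c(\delta)m'+f(m)+\delta=0 .
\end{equation}
So $m(x+c(\delta)s,\delta)$ is a travelling wave. All derivatives of $m$ in $(z,\delta)$ are bounded, and $m'$ decays exponentially, uniformly in $\delta$. Moreover $m(-z,-\delta)=-m(z,\delta)$, the speed $c$ is odd, and $c'(0)=c_0$.

\begin{lemma}\label{stab}
There are $\ell_0,\eta_0>0$ with the following property. If $|\delta|\le\delta_1$ and $Q$ is a bounded solution of $Q_s=Q_{xx}+f(Q)+\delta$ on $\R$ with uniformly continuous initial datum and $\eta=\|Q(\cdot,0)-m(\cdot,\delta)\|_\infty\le\eta_0$, then
\[
\inf_{x_0}\|Q(\cdot,\ell_0)-m(\cdot+x_0,\delta)\|_\infty\le\eta/2 .
\]
\end{lemma}
\begin{proof}
Consider $A_\delta=\partial_z^2-c\,\partial_z+f'(m)$ on the bounded uniformly continuous functions. It is classical that $0$ is a simple eigenvalue with eigenfunction $m'$, and that $e^{sA_\delta}$ converges in norm to a projection onto $\R m'$ as $s\to\infty$ (\cite{Sa76}, \cite[Section 5.4]{He81}). Let $\nu_j(\delta)$ be the norm of $e^{jA_\delta}$ on the quotient by $\R m'$. It tends to zero as $j\to\infty$, is submultiplicative in $j$, and is continuous in $\delta$ for $j\ge1$. Cover $[-\delta_1,\delta_1]$ by finitely many sets $\{\nu_j<\frac14\}$, $j\in\mathbb N$, and let $\ell_0$ be the product of these $j$. Then $\nu_{\ell_0}<\frac14$ for all $\delta$.

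In the frame moving with the wave, Duhamel's formula gives
\[
Q(\ell_0)=m+e^{\ell_0A_\delta}(Q(0)-m)+O(\eta^2)=m+x_0m'+w+O(\eta^2),
\]
with $\|w\|_\infty\le\eta/4$ and $|x_0|\le C\eta$. Since $m+x_0m'=m(\cdot+x_0)+O(\eta^2)$, the claim follows.
\end{proof}

Let $\mathcal H_\theta$ be the set of smooth $b\colon[0,S]\to[-\delta_1,\delta_1]$ with $|\dot b|\le\theta$. For $b\in\mathcal H_\theta$ let $Q$ solve
\begin{equation}\label{1D}
Q_s=Q_{xx}+f(Q)+b(s),\qquad Q(x,0)=m(x,b(0)).
\end{equation}
By the maximum principle $Q_x>0$.

\begin{lemma}\label{front}
There are positive constants $\theta_0,C,M,q_0,\mu,\Theta$, independent of $S$, such that the following holds for $\theta\le\theta_0$ and $b\in\mathcal H_\theta$. The function $Q(\cdot,s)$ has a unique zero $-X(s)$, and $\phi(z,s)=Q(z-X(s),s)$ satisfies:
\begin{itemize}
\item[(i)] $\|\phi(\cdot,s)-m(\cdot,b(s))\|_{C^2}+|\dot X(s)-c(b(s))|\le C\theta$.
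\item[(ii)] $|\phi(z,s)-m_\pm(b(s))|\le q_0/2$ and $\pm\phi(z,s)\ge a_*+3q_0$ for $\pm z\ge M$.
\item[(iii)] $\Theta\phi_z-f'(\phi+q)\ge\mu$ for $|q|\le2q_0$.
\item[(iv)] $\phi_z+|\phi_{zz}|\le Ce^{-\mu|z|}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $e_j$ be the uniform distance from $Q(\cdot,j\ell_0)$ to the translates of $m(\cdot,b(j\ell_0))$. Freezing $b$ on a time interval of length at most $2\ell_0$ changes the solution by at most $C\theta$. So Lemma \ref{stab} gives $e_{j+1}\le e_j/2+C\theta$ as long as $e_j<\eta_0$. Since $e_0=0$, we get $e_j\le2C\theta$ for all $j$ if $\theta_0$ is small.

On $[j\ell_0,(j+2)\ell_0]$ the difference $w$ between $Q$ and a suitable exact wave with $\delta=b(j\ell_0)$ is therefore $O(\theta)$. It solves $w_s-w_{xx}=aw+b-\delta$, with a coefficient $a$ which is bounded in a H\"older norm. By the Schauder estimates $\|w(\cdot,s)\|_{C^2}\le C\theta$ on the second half of the interval. For $j=0$ this holds on the whole interval, as $w(\cdot,0)=0$. Since $m'(0,\delta)$ is bounded below, the zeros of $Q$ and of the wave are $O(\theta)$ apart. This gives the first bound in (i). The second follows from it, from \eqref{TW}, and from the identity $\dot X=Q_s/Q_x$ at $x=-X$.

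Choose $q_0$ with $|m_\pm|\ge a_*+4q_0$, then $M$ with $|m-m_\pm|\le q_0/4$ for $\pm z\ge M$. For small $\theta_0$, (ii) follows from (i). By (ii), $f'(\phi+q)$ is bounded above by a negative constant on $\{|z|\ge M\}$. By (i), $\phi_z$ is bounded below on $\{|z|\le M\}$. This gives (iii). Finally $w=\phi_z$ solves $w_s=w_{zz}-\dot Xw_z+f'(\phi)w$. After decreasing $\mu$, the function $Ce^{-\mu|z|}$ is a supersolution on $\{|z|\ge M\}$. Together with the parabolic gradient estimate this gives (iv).
\end{proof}

We write $X[b]$ for the front position. By symmetry $X[-b]=-X[b]$. Part (i) is far too weak to determine $X$ on the time scale $\epsilon^{-2}$. We use the following bound on its derivative with respect to $b$.

\begin{lemma}\label{response}
Let $\theta\le\theta_0$, let $b=b_\alpha\in\mathcal H_\theta$ depend smoothly on a parameter $\alpha$, and put $k=\partial_\alpha b$. Then
\[
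\Bigl|\partial_\alpha X[b](s)-\int_0^sc'(b)k\Bigr|\le C\int_0^s\bigl(|\dot k|+\theta|k|\bigr).
\]
\end{lemma}
\begin{proof}
Let $\mathcal L=\partial_s-\partial_x^2-f'(Q)$. Then $\mathcal LQ_x=0$ and $\mathcal L\,\partial_\alpha Q=k$. The function
\[
P(x,s)=k(s)\,m_\delta\bigl(x+X(s),b(s)\bigr)+Q_x(x,s)\int_0^sc'(b)k
\]
agrees with $\partial_\alpha Q$ at $s=0$. Differentiating \eqref{TW} in $\delta$ gives $c\,m_\delta'-m_\delta''-f'(m)m_\delta=1-c'm'$. With Lemma \ref{front} (i) we obtain
\[
\mathcal LP=\dot k\,m_\delta+k\bigl(\dot b\,m_{\delta\delta}+\dot Xm_\delta'-m_\delta''-f'(Q)m_\delta+c'Q_x\bigr)=k+O(|\dot k|+\theta|k|).
\]
Let $q$ solve $\dot q+\mu q=C(|\dot k|+\theta|k|)$ with $q(0)=0$, and put $\beta=\Theta\int_0^sq$. By Lemma \ref{front} (iii), $\mathcal L(q+\beta Q_x)\ge\dot q+\mu q$. So the maximum principle gives $|\partial_\alpha Q-P|\le q+\beta Q_x$. Both $q$ and $\beta$ are at most $C\int_0^s(|\dot k|+\theta|k|)$. Now evaluate at $x=-X$. There $m_\delta=0$, $\partial_\alpha Q=Q_x\,\partial_\alpha X$, and $Q_x$ is bounded below.
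\end{proof}

We apply this to a truncation of the noise. Fix a smooth odd function $\psi$ with $\psi(\delta)=\delta$ for $|\delta|\le\delta_0$, $|\psi|\le\delta_1$, $|\psi'|\le1$ and $\psi''$ bounded. Put
\[
\lambda=|\log\epsilon|,\qquad\theta=\lambda^{-3/4},\qquad \mathcal P=\{(\epsilon,\tau):24\sigma^2\epsilon^2\lambda\le\tau\le1\}.
\]

\begin{prop}\label{conc}
Fix $T>0$. Almost surely, for all $(\epsilon,\tau)\in\mathcal P$ with $\epsilon$ small enough,
\begin{equation}\label{typical}
\sup_{[0,S]}|\dot h|\le C\theta,\qquad \bigl\|(|h|-\tfrac13)_+\bigr\|_{L^2(0,S)}\le C\epsilon^{-2/5},\qquad \sup_{[0,S]}\epsilon|Y|\le C\lambda^{-1/8},
\end{equation}
where $Y(s)=X[\psi(h)](s)-c_0\int_0^sh$. In particular $\epsilon X[\psi(h)](t/\epsilon^2)\to c_0W(t)$ uniformly on $[0,T]$ as $(\epsilon,\tau)\to0$ in $\mathcal P$.
\end{prop}
\begin{proof}
We use two forms of Gaussian concentration \cite{Le96}. First, suppose that a functional of $B$ changes by at most $A\|\dot g\|_2$ under every shift $B\mapsto B+g$. Then it exceeds its mean by $z$ with probability at most $e^{-z^2/2A^2}$. Second, if $\PP[B\in\mathcal A]\ge\frac13$ and $z\ge1$, then $B\in\mathcal A+\{g:\|\dot g\|_2\le z\}$ outside an event of probability $e^{-(z-1)^2/2}$.

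The shift changes $h$ by $k=\rho_L*\dot g$. On $\mathcal P$ we have $L\ge24\sigma^2\lambda$, and Young's inequality gives
\begin{equation}\label{young}
\|k\|_2+\|k\|_4+L\|\dot k\|_2+L^{3/2}\|\dot k\|_\infty\le C\|\dot g\|_2 .
\end{equation}
Call an event {\em negligible} if its probability is at most $C\exp(-\lambda^{5/4}/C)$, uniformly on $\mathcal P$. A union of $\epsilon^{-C}$ such events is again negligible. In Steps 1 and 2 the pair $(\epsilon,\tau)$ is fixed.

{\em Step 1.} The supremum of $|\dot h|$ over an interval of length $L$ has mean $CL^{-3/2}$ by scaling, and $\theta L^{3/2}\ge\lambda^{3/4}/C$. Next, $\EE\|h\|_{L^4(0,S)}\le CS^{1/4}L^{-1/2}=o(S^{1/4}\theta^{1/2})$. Hence, outside a negligible event, $B$ belongs to the convex symmetric set
\[
\mathcal G=\Bigl\{\sup_{[0,S]}|\dot h|\le\theta,\quad\int_0^Sh^4\le\theta^2S\Bigr\}.
\]
Since $h(s)$ has variance $\sigma^2/L$, we also have $\EE(|h(s)|-\frac13)_+^2\le Ce^{-L/18\sigma^2}\le C\epsilon^{4/3}$. So the second quantity in \eqref{typical} has mean at most $C\epsilon^{-1/3}$, and it exceeds $\epsilon^{-2/5}$ only on a negligible event.

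{\em Step 2.} Let $B$ and $B+g$ belong to $\mathcal G$. By convexity, Lemma \ref{response} applies to $b_\alpha=\psi(h_\alpha)$, where $h_\alpha=h+\alpha k$ and $0\le\alpha\le1$. The function $c'(\psi(\delta))\psi'(\delta)$ is smooth, bounded and even, so it differs from $c_0$ by at most $C\delta^2$. With the Cauchy-Schwarz inequality and \eqref{young} we get
\begin{equation}\label{lip}
\bigl|Y[B+g](s)-Y[B](s)\bigr|\le C\sup_\alpha\int_0^S\bigl(|\dot k|+\theta|k|+h_\alpha^2|k|\bigr)\le C\theta\sqrt S\,\|\dot g\|_2 .
\end{equation}
As $Y$ is odd in $B$, the set $\mathcal A=\mathcal G\cap\{Y(s)\le0\}$ has probability at least $\frac12\PP[B\in\mathcal G]\ge\frac13$. So outside a negligible event $B$ lies in $\mathcal G$ and differs from an element of $\mathcal A$ by a shift with $\|\dot g\|_2\le\lambda^{5/8}$. Then \eqref{lip} gives $\epsilon Y(s)\le C\lambda^{-1/8}$. The same holds for $-Y(s)$. We take the union over integers $s\le S$. On $\mathcal G$ the oscillation of $Y$ over a unit interval is at most $C(1+\|h\|_{L^4(0,S)})\le C\epsilon^{-1/2}$. Thus \eqref{typical} holds outside a negligible event.

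{\em Step 3.} In $\mathcal P\cap\{2^{-j-1}<\epsilon\le2^{-j}\}$ choose a $2^{-10j}$-net with $O(2^{20j})$ points. By the Borel-Cantelli lemma, almost surely \eqref{typical} holds at all net points for large $j$, with $T+1$ in place of $T$. From
\[
h(s)=\epsilon\tau^{-2}\int\rho'\bigl((\epsilon^2s-t)/\tau\bigr)W(t)\,dt
\]
and $\tau\ge\epsilon^2$ we see that, for $s\le S$, the derivatives of $h(s)$ and $\dot h(s)$ in $(\epsilon,\tau)$ are bounded by $C\epsilon^{-4}\sup_{|t|\le T+2}|W(t)|$. Passing to the nearest net point therefore changes $h$ and $\dot h$ by $O(\epsilon^6)$. By Lemma \ref{response} it changes $Y$ by $O(\epsilon^4)$. This proves \eqref{typical} on all of $\mathcal P$. The last claim follows because $\epsilon\int_0^{t/\epsilon^2}h=W*\rho_\tau(t)-W*\rho_\tau(0)$.
\end{proof}

\section{Construction of sub- and supersolutions}\label{secCSS}

In this section space and time are rescaled, and we keep the names $D$ and $G$ for $\epsilon^{-1}D$ and $\epsilon^{-1}G$. Let $w$ be a continuous solution of \eqref{LS} driven by a smooth path $\zeta$. Put
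\[
K=\{w\le0\},\qquad K_s=\{w(\cdot,s)\le0\},\qquad d(x,s)=\dist(x,K_s)\in[0,\infty].
\]
The function $\mathbf 1_{\{w>0\}}$ is an increasing limit of solutions $\vartheta(w)$, so it is a supersolution. This has the following consequence. Suppose that a smooth function $\varphi$, restricted to $K\cap\{s\le s_0\}$, has a local maximum at $(x_0,s_0)$ with $s_0>0$. Suppose also that $x_0\in G$ or $\partial_\nu\varphi(x_0,s_0)<0$. Then at this point
\begin{equation}\label{visc}
\varphi_s\ge\Delta\varphi-D^2\varphi\,\hat\nn\cdot\hat\nn+\dot\zeta\,|\nabla\varphi|
\end{equation}
for some unit vector $\hat\nn$, which equals $\nabla\varphi/|\nabla\varphi|$ if $\nabla\varphi\ne0$.

The next lemma reduces the construction of barriers to one dimension.

\begin{lemma}\label{reduce}
Let $R>1$, and assume one of the following: {\em(a)} $G=D$; {\em(b)} $d\ge R$ on $\partial D$ at all times; {\em(c)} $d=0$ on $\partial D$ at all times. Let $\Phi(r,s)$ be smooth on $[0,\infty)\times[s_1,s_2]$, nondecreasing in $r$, and constant in $r$ on $[0,1]$ and on $[R,\infty]$. Suppose that
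\[
\mathcal N\Phi:=\Phi_s+\dot\zeta\,\Phi_r-\Phi_{rr}-f(\Phi)-h\ge0 .
\]
If $u\le\Phi(d,s)$ on $\overline D$ for $s=s_1$, then the same holds for all $s\in[s_1,s_2]$.
\end{lemma}
\begin{proof}
Since $\Phi(R,\cdot)$ is a supersolution of \eqref{ODE}, we have $u\le\Phi(R,s)$. This settles the times at which $K_s$ is empty. Choose smooth functions $\omega_D$ and $\omega_G\ge0$ with positive normal derivative on $\partial D$ and $\partial G$ respectively, and with $\omega_G=0$ on $\overline D$ if $G\ne D$. For $\alpha>0$ maximize
\[
\Psi(x,x',s)=e^{-2s}\bigl(u(x,s)-\Phi(|x-x'|,s)\bigr)-\alpha\omega_D(x)-\alpha\omega_G(x')
\]
over $x\in\overline D$, $x'\in K_s$ and $s\in[s_1,s_2]$. Suppose that the claim fails. Then for small $\alpha$ the maximum point $(x_0,x_0',s_0)$ has $s_0>s_1$, and there $u-\Phi$ is bounded below by a positive number independent of $\alpha$. Write $x_0-x_0'=r_0\nn$ with $r_0\ge0$ and $|\nn|=1$.

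If $x_0\in\partial D$, then $\Phi_r\,\nn\cdot\nu(x_0)\ge0$. In case (a) this follows from convexity. In case (b) we have $r_0\ge R$, so $\Phi_r=0$. In case (c) with $G\ne D$, comparison with the point $(x_0,x_0,s_0)$ shows that $\Phi(r_0,s_0)=\Phi(0,s_0)$, so again $\Phi_r=0$. Since $\partial_\nu u=0$, the normal derivative of $\Psi$ in $x$ would be negative, which is impossible at a maximum. Hence $x_0\in D$, and
\begin{equation}\label{hess}
D^2u\le\Phi_{rr}\,\nn\otimes\nn+\frac{\Phi_r}{r_0}(I-\nn\otimes\nn)+O(\alpha),
\end{equation}
where the terms with $\Phi$ vanish if $r_0\le1$.

Now use the test function $\varphi(x',s)=\Psi(x'+x_0-x_0',x',s)$. Its gradient at $(x_0',s_0)$ is $e^{-2s_0}\Phi_r\nn-\alpha\nabla\omega_G$. If $x_0'\in\partial G$, its normal component is negative, because $G$ is convex. So \eqref{visc} gives
\[
u_s-\Phi_s-2(u-\Phi)\ge\Delta u-D^2u\,\hat\nn\cdot\hat\nn+\dot\zeta\,\Phi_r-O(\alpha).
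\]
Let $\alpha\to0$ along a sequence for which $(r_0,s_0)$ converges. If $\Phi_r>0$ at the limit point, then $\hat\nn-\nn\to0$. If $\Phi_r=0$ there, then also $\Phi_{rr}=0$, because $\Phi_r\ge0$. In both cases \eqref{hess} gives $D^2u\,\hat\nn\cdot\hat\nn\le\Phi_{rr}+o(1)$. From the equation for $u$ and $\mathcal N\Phi\ge0$ we conclude that
\[
2(u-\Phi)\le f(u)-f(\Phi)+o(1)\le u-\Phi+o(1).
\]
This is a contradiction.
\end{proof}

Near the threshold $h$ is not uniformly small, so the two phases do not stay close to $\pm1$. They follow the solutions $y_\pm$ of \eqref{ODE} with $y_\pm(0)=\pm1$. The next statement is formulated in the original variables. It needs no regularity of $U_0$.

\begin{prop}\label{path}
Fix $T>0$. Almost surely the following holds. Let $(\epsilon,\tau)\to0$ along any sequence in $\mathcal P$ for which $\sup_{[0,S]}|h|\le\delta_*$. Then
\[
u^\epsilon(x,t)-y_\pm(t/\epsilon^2)\to0
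\]
uniformly on compact subsets of $\{\pm v>0\}\cap\{x\in\overline D,\ 0<t\le T,\ t<T^*\}$. For well prepared data $t=0$ may be included.
\end{prop}
\begin{proof}
Fix a path of $W$ for which Proposition \ref{conc} holds, as well as Proposition \ref{noise} (iii) at $t=0$. Then $h(0)\to0$ and $\sup_{[0,S]}|\dot h|\to0$. Shortening the time interval, we may assume $T<T^*$. Let $Q$, $X$ and $\phi$ be as in Lemma \ref{front} with $b=\psi(h)$.

Consider a compact set on which $v\le-2a<0$. Choose $0<a'\le a/2$. If $G\ne D$, take $a'$ smaller than the distance from $\{v(\cdot,t)\le0\}$ to $\partial D$ for all $t\le T$, measured in the original variables. Choose a smooth path $Z$ with $Z(0)=0$, $|Z-c_0W|\le a'/16$ and $|v^Z-v|\le a/2$. Put
\[
w(x,s)=v^Z(\epsilon x,\epsilon^2s)+a,\qquad\zeta(s)=\epsilon^{-1}Z(\epsilon^2s),\qquad R=a'/\epsilon .
\]
Then $K$ contains the rescaled compact set, and (a) or (b) of Lemma \ref{reduce} holds. For small $\epsilon$ we have $|\dot\zeta|\le1$ and, by Proposition \ref{conc}, $|X-\zeta|\le R/8$.

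The other phase is treated by the same argument after changing the signs of $u$, $v$ and $W$. In that case, if $G\ne D$, we take $2a\le\min_{\partial D\times[0,T]}v$, so that (c) holds. We therefore only construct supersolutions.

Let $p$ be smooth, with $p(r)=r$ on $[2,R-2]$, constant on $[0,1]$ and on $[R,\infty]$, and with $0\le p'\le1$ and $|p''|\le2$. Write
\[
z_\beta(r,s)=p(r)-R/2+X(s)-\zeta(s)+\beta .
\]

{\em Step 1: a barrier for arbitrary forcing.} Let $y$ solve \eqref{ODE} with $y(s_1)\ge-N$. Suppose that $u(\cdot,s_1)\le y(s_1)$ wherever $p(d)\le r_1$. Then for $s\ge s_1$
\begin{equation}\label{crude}
u\le y(s)+2N\exp\bigl(5(s-s_1)+p(d)-r_1\bigr).
\end{equation}
Indeed, this holds at $s_1$ because $u\le N$. The right-hand side has the form $\Phi(d,s)$, and $f'\le1$ gives $\mathcal N\Phi\ge(5+\dot\zeta p'-p'^2-p''-1)(\Phi-y)\ge0$. So Lemma \ref{reduce} applies.

{\em Step 2: the front barrier.} Suppose that $|h|\le\delta_0$ on $[s_1,s_2]$, and that
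\begin{equation}\label{state}
u(\cdot,s)\le\phi\bigl(z_\beta(d,s),s\bigr)+q_0
\end{equation}
holds for $s=s_1$ and some $\beta=\beta_1\ge0$. Put
\[
q(s)=q_0\bigl(e^{-\mu(s-s_1)}+\epsilon^2\bigr),\qquad\beta(s)=\beta_1+\Theta\int_{s_1}^sq,
\]
and assume that $\beta(s_2)\le R/8$. Consider
\[
\Phi(r,s)=\phi\bigl(z_{\beta(s)}(r,s),s\bigr)+q(s)=Q\bigl(p(r)-R/2-\zeta(s)+\beta(s),s\bigr)+q(s).
\]
As $\psi(h)=h$ on $[s_1,s_2]$, equation \eqref{1D} gives
\[
\mathcal N\Phi=\dot q+\Theta qQ_x-\bigl(f(Q+q)-f(Q)\bigr)+(1-p'^2)Q_{xx}-\bigl(p''+(1-p')\dot\zeta\bigr)Q_x .
\]
By Lemma \ref{front} (iii) the first three terms add up to at least $\dot q+\mu q=\mu q_0\epsilon^2$. The other two vanish unless $|z_{\beta(s)}|\ge R/4-2$. By Lemma \ref{front} (iv) they are $O(e^{-\mu R/4})$. So $\mathcal N\Phi\ge0$ for small $\epsilon$, and
\begin{equation}\label{fine}
u\le\phi\bigl(z_{\beta(s)}(d,s),s\bigr)+2q_0\qquad\text{on }[s_1,s_2].
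\end{equation}

{\em Step 3: large values of the noise.} By \eqref{data} there is $\eta\in(0,1)$ such that $u(\cdot,0)\le-\eta$ wherever $d\le R$. We fix $\ell\ge1$ so large that, for small $\epsilon$, solutions of \eqref{ODE} have the following properties.
\begin{itemize}
\item[(A)] If $y(0)=-\eta$, then $y(\ell)\le-a_*$.
\item[(B)] Let $|h|\le\delta_0$ on $[s-\ell,s]$. Then $y(s-\ell)\le N$ implies $y(s)\le m_+(h(s))+q_0/4$, and $y(s-\ell)\le-a_*$ implies $y(s)\le m_-(h(s))+q_0/4$.
\end{itemize}
This is possible by comparison with the autonomous equations, since $h(0)\to0$ and $\sup|\dot h|\to0$.

Divide $[0,S]$ into blocks of length $\ell$, the last one possibly shorter. Call a block {\em loud} if it is the first one or if $|h|>\delta_0$ somewhere in it. Call it {\em bad} if it or its predecessor is loud. In a loud block other than the first, $|h|\ge0.34$ throughout. So by \eqref{typical} there are at most $C\epsilon^{-4/5}$ bad blocks.

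Let $[s_1,s_2]$ be a maximal run of bad blocks. If $s_1=0$, put $\beta=0$ and $y(0)=-\eta$. If $s_1>0$, assume inductively that \eqref{fine} holds at $s_1$ with the value $\beta$, and put $y(s_1)=-a_*$. In both cases $u(\cdot,s_1)\le y(s_1)$ wherever $z_\beta(d,s_1)\le-M$; in the second case this uses Lemma \ref{front} (ii). Since $\dot X$ and $\dot\zeta$ are bounded, \eqref{crude} gives
\begin{equation}\label{bad}
u\le y(s)+2N\exp\bigl(C(s-s_1)+z_\beta(d,s)+M\bigr)\qquad\text{on }[s_1,s_2].
\end{equation}
Here $y(s)\le-a_*$ for $s\ge\max\{s_1,\ell\}$, by (A) and because $|h|\le\delta_*$.

If $s_2<S$, the last block of the run is not loud. By (B), at time $s_2$ we have $y\le m_-(h)+q_0/4$, and $u\le m_+(h)+q_0/4$ everywhere. Put $\beta'=\beta+C'(s_2-s_1)$. For a large constant $C'$, the second term in \eqref{bad} is at most $q_0/4$ at time $s_2$ wherever $z_{\beta'}\le M$. By Lemma \ref{front} (ii), $\phi\ge m_--q_0/2$ everywhere and $\phi\ge m_+-q_0/2$ on $[M,\infty)$. So \eqref{state} holds at $s_2$ with the value $\beta'$, and Step 2 applies until the next run begins.

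We alternate in this way up to time $S$. The total increase of $\beta$ is at most $C\epsilon^{-4/5}+\Theta q_0T$. This is less than $R/8$ for small $\epsilon$, as Step 2 requires.

{\em Step 4: conclusion.} If $p(d)\le R/8$, then $z_\beta\le-R/8$. Every run has length $O(\epsilon^{-4/5})=o(R)$. So \eqref{fine} and \eqref{bad} give
\[
u\le-a_*+\epsilon\qquad\text{if }p(d)\le R/8\text{ and }\ell\le s\le S.
\]
Fix $j\ge1$ and let $(x,s)\in K$ with $x\in\overline D$ and $s\ge\ell+j$. Let $y_1\le y_2$ be the solutions of \eqref{ODE} which start from $-N$ and $-a_*$ at time $s-j$. Apply \eqref{crude} on $[s-j,s]$ with $r_1=R/8$ and the initial value $-a_*+\epsilon$. Together with the comparison principle it gives
\[
y_1(s)\le u(x,s)\le y_2(s)+\epsilon e^j+2Ne^{5j+2-R/8}.
\]
Also $y_1\le y_-\le y_2$. On $(-\infty,-a_*]$ we have $f'(y)\le-2\sqrt3\,(|y|-a_*)$. Hence $\frac{d}{ds}(y_2-y_1)\le-\sqrt3\,(y_2-y_1)^2$, and $y_2(s)-y_1(s)\le1/j$. So $|u-y_-|\le1/j+o(1)$ on $K\cap\{s\ge\ell+j\}$, and $j$ is arbitrary.

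For well prepared data it remains to treat $s\le\ell+j$. There \eqref{crude} with $s_1=0$, $r_1=R/2$ and $y(0)=-1+o(1)$ gives $u\le y_-+o(1)$ on $K$. The lower bound follows from $u_0^\epsilon\ge-1-o(1)$ by comparison with \eqref{ODE}.
\end{proof}

\section{Loss of the interface and proof of the main theorem}\label{secLoss}

We now make no assumption on $L\ge0$. The difference $w\ge0$ of two ordered solutions of \eqref{ODE} satisfies $\dot w\le w-w^3/4$, so the bound $w\le2N$ is preserved. While both solutions are at least $0.9$, we have $\dot w\le-w$.

\begin{lemma}\label{flip}
Let $\alpha>0$, and consider a sequence $\epsilon\to0$ along which $L$ converges in $[0,\infty]$. For small $\epsilon$ there are a time $\ell$ and an event $E$, determined by the increments of $B$ in $[0,\ell]$, such that on $E$
\[
w(0)\le2N\quad\text{implies}\quad w(\ell+L)\le\frac\alpha{2L+1}
\]
for all pairs of ordered solutions. If $L$ is bounded, then $\ell$ and $\PP[E]>0$ do not depend on $\epsilon$. If $L\to\infty$, then $\ell=12L$ and $\PP[E]\ge\tau\Lambda_\epsilon/C$, with $C$ depending only on $\rho$.
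\end{lemma}
\begin{proof}
Let $L$ be bounded, and let $E$ be the event that $|B(s)-B(0)-s|\le\frac1{20}$ on $[0,\ell]$. On $E$ the function $b(s)=\int_L^sh-(s-L)$ is bounded by $\frac1{10}$ on $[L,\ell-L]$. The function $\tilde y=y-b$ solves $\dot{\tilde y}=f(\tilde y+b)+1$. The right-hand side is at least $\frac12$ for $\tilde y\le1$, and it grows cubically as $\tilde y\to-\infty$. So every solution satisfies $y\ge0.9$ on $[L+C,\ell-L]$. Hence $w(\ell+L)\le2Ne^{4L+C-\ell}$, and it suffices to take $\ell$ large.

Now let $L\to\infty$. The correlation function of $h$ is $\Gamma(\cdot/L)$, where $\Gamma=\sigma^{-2}\rho*\rho\ge0$. Since $1-\Gamma(x)=\|\rho(\cdot+x)-\rho\|_2^2/2\sigma^2$, we have $x^2/C_1\le1-\Gamma(x)\le C_1x^2$ for $|x|\le1$. For $s_0\in[2L,3L]$ write
\[
h(s_0+Lx)=h(s_0)\Gamma(x)+L^{-1/2}\,\Xi(x).
\]
The smooth Gaussian process $\Xi$ vanishes at $0$ and is independent of $h(s_0)$, and its law depends only on $\rho$. Choose $A$ such that $|\Xi(x)|\le A|x|$ on $[-1,8]$ with probability at least $\frac12$. Let $E(s_0)$ be the event that this bound holds and that
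\[
\delta_*+A'/L\le h(s_0)\le\delta_*+(A'+1)/L,\qquad\text{where }A'=18+A+C_1 .
\]
It is determined by the increments of $B$ in $[0,12L]$, and
\[
\PP[E(s_0)]\ge C^{-1}L^{-1/2}e^{-L\delta_*^2/2\sigma^2}=C^{-1}L^{-1/2}\,\tau\Lambda_\epsilon .
\]

On $E(s_0)$ we have $h\ge\delta_*+18/L$ for $|s-s_0|\le\sqrt L$. For $y\le1$,
\[
f(y)+\delta_*=(y+a_*)^2(2a_*-y)\ge(y+a_*)^2/7 .
\]
So in this time interval every solution reaches $1$, because
\[
\int_\R\frac{dy}{(y+a_*)^2/7+18/L}=\pi\sqrt{7L/18}<2\sqrt L .
\]
Up to time $s_0+8L$ we have $h\ge-8AL^{-1/2}>-f(0.9)$. Thus $y\ge0.9$ on $[4L,10L]$. It follows that $w(13L)\le2Ne^{-6L+3L}$, which is small enough.

Finally, on $E(s_0)$ and for $|x|\le1$ we have $h(s_0+Lx)-h(s_0)\le-\delta_*x^2/C_1+AL^{-1/2}|x|$. This is negative if $|x|\ge C_2L^{-1/2}$, for a suitable $C_2$. So $E(s_0)$ and $E(s_0')$ are disjoint if $|s_0-s_0'|\ge C_2\sqrt L$. Let $E$ be the union of the events $E(s_0)$ over a grid of this spacing in $[2L,3L]$.
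\end{proof}

Once two solutions are close, the noise could separate them again. A small Cameron-Martin shift shows that this is unlikely.

\begin{prop}\label{sync}
Fix $t,\eta>0$ and let $S=t/\epsilon^2$. Let $\underline y$ and $\overline y$ solve \eqref{ODE} with initial values $-N$ and $N$. There is $c_1>0$, depending only on $\rho$, such that
\[
\PP\bigl[\overline y(S)-\underline y(S)>\eta\bigr]\le e^{-c_1t\Lambda_\epsilon}+o(1).
\]
\end{prop}
\begin{proof}
It suffices to argue along sequences for which $L$ converges in $[0,\infty]$. Fix $\alpha>0$ and put $\alpha'=\alpha/(2L+1)$. Fill $[0,S]$ with as many consecutive blocks $[s_j,s_j+\ell+2L+1]$ as possible. Let $E_j$ be the event of Lemma \ref{flip} translated by $s_j$, and let $\mathcal E=\bigcup_jE_j$. The $E_j$ are independent. If $L$ is bounded, then $\PP[\mathcal E^c]\to0$. If $L\to\infty$, there are eventually at least $t/(15\tau)$ blocks, so $\PP[\mathcal E^c]\le e^{-c_1t\Lambda_\epsilon}$.

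On $\mathcal E$ let $j$ be the first index for which $E_j$ occurs. Define $g$ by $g(0)=0$ and $\dot g=2\alpha'\mathbf 1_{[s_j+\ell,\,s_j+\ell+2L+1]}$. The shift $B\mapsto B+g$ does not decrease $h$. It increases $h$ by $2\alpha'$ on $[s_*,s_*+1]$, where $s_*=s_j+\ell+L$. Put $w_g=\underline y[B+g]-\overline y[B]$. By comparison and Lemma \ref{flip}, $w_g(s_*)\ge-\alpha'$. On $[s_*,s_*+1]$ we have $\dot w_g\ge w_g+2\alpha'\ge\alpha'$ as long as $w_g<0$. So $w_g\ge0$ at time $s_*+1$, and by comparison also afterwards. Hence
\[
\underline y[B+g](S)\ge\overline y[B](S)\qquad\text{on }\mathcal E.
\]
Condition on the increments of $B$ in all the intervals $[s_i,s_i+\ell]$. These determine $\mathcal E$ and $g$, and $\dot g$ is supported outside these intervals. So the conditional laws of $B$ and $B+g$ differ in total variation by at most $\frac12\|\dot g\|_2\le\alpha$. Therefore
\begin{equation}\label{atan}
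\EE\bigl[\mathbf 1_{\mathcal E}\bigl(\arctan\overline y(S)-\arctan\underline y(S)\bigr)\bigr]\le\pi\alpha .
\end{equation}

Put $b(s)=\int_{S-1}^sh$. The cubic damping in the equation for $y-b$ gives $|y(S)|\le C(1+\sup_{[S-1,S]}|b|)$ for every solution of \eqref{ODE}. Since $b$ is an average of Brownian increments, the expectation of this supremum is bounded uniformly in $L$. So $\overline y(S)$ and $\underline y(S)$ are tight. The integrand in \eqref{atan} is nonnegative. It follows that $\PP[\mathcal E,\ \overline y(S)-\underline y(S)>\eta]$ is bounded by a quantity which tends to zero with $\alpha$, uniformly in small $\epsilon$. As $\alpha$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MR}]
Part (i) follows from Proposition \ref{nofat} and Fubini's theorem. Part (iv) follows from Proposition \ref{sync}, since $\underline y\le u\le\overline y$.

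We turn to (ii). Fix $t=T>0$. We first claim that, almost surely, \eqref{conv} holds along every sequence as in Proposition \ref{path}. By Proposition \ref{noise} (iii) we have $h(S)\to0$. By \eqref{typical}, $h\to0$ uniformly on $[S-j,S]$ for every $j$. Since $a_*\le\pm y_\pm\le N$, this implies $y_\pm(S)\to\pm1$. Proposition \ref{path}, part (i) and bounded convergence now prove the claim.

Suppose that $\Lambda_\epsilon\to0$. Then $(\epsilon,\tau_\epsilon)\in\mathcal P$ for small $\epsilon$, because $\tau\le24\sigma^2\epsilon^2\lambda$ would imply $\Lambda_\epsilon\ge\epsilon^{-2/9}/(C\lambda)$. Every sequence $\epsilon\to0$ has a subsequence along which $\sum\Lambda_\epsilon<\infty$. By Proposition \ref{noise} (i), almost surely $\sup_{[0,S]}|h|\le\delta_*$ eventually along this subsequence. So the claim gives \eqref{conv} in probability.

Suppose next that $\liminf L/\lambda>27\sigma^2$. Then $|\log\tau|\le2\lambda$ for small $\epsilon$, and Proposition \ref{noise} (ii) gives almost surely
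\begin{equation}\label{suph}
\sup_{[0,S]}|h|\le(2\sigma+o(1))\sqrt{\lambda/L}.
\end{equation}
The right-hand side is eventually less than $2/\sqrt{27}=\delta_*$. So \eqref{conv} holds almost surely.

Conversely, suppose that $\Lambda_\epsilon\ge\Lambda>0$ along a sequence. By \eqref{short} there are $r>0$ and two balls in $D$ with the following property. If $t\le r^2$ and $\sup_{[0,t]}|c_0W|\le r$, then $t<T^*$, and $\chi_t$ equals $1$ on one ball and $-1$ on the other. If in addition $\osc_Du^\epsilon(\cdot,t)\le1$, the norm in \eqref{conv} is bounded below by a positive constant. By (iv), both events occur together with probability at least
\[
1-e^{-c_1t\Lambda}-4e^{-r^2/(2c_0^2t)}-o(1).
\]
For small fixed $t$ this has a positive limit. So \eqref{conv} does not hold in probability.

It remains to prove (iii). If $L/\lambda\to\infty$, then \eqref{suph} shows that almost surely $h\to0$, and hence $y_\pm\to\pm1$, uniformly on $[0,S]$ for every $T$. Proposition \ref{path} gives the locally uniform convergence. Let $I$ be a compact interval on which every $\Sigma_t$ has measure zero. The measure of $\{|v(\cdot,t)|\le a\}$ is upper semicontinuous in $t$ and decreases to zero as $a\downarrow0$. By Dini's theorem it does so uniformly on $I$. Since $|u^\epsilon|\le N$, the convergence \eqref{conv} is uniform on $I$.
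\end{proof}

\end{document}
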